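\documentclass[leqno]{amsart}
\usepackage{amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{thm}[subsubsection]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{condition}[subsubsection]{Condition}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\tr}{\operatorname{tr}}
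\newcommand{\sEnd}{\mathcal{E}nd}

\begin{document}

\title{Poisson models and quantum function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The canonical quantization of a smooth projective Poisson variety $X$ with $H^1(X,\OO_X)=H^2(X,\OO_X)=0$ has a skew field of rational functions. We prove that this skew field depends only on the Poisson field $\C(X)$, in every dimension and with no condition on the bracket. In particular, all birational symplectomorphisms of affine space act on the Weyl skew field over $\C((\hbar))$.

The geometric input is a factorization of birational Poisson maps through Poisson varieties of klt type. It rests on a Monge--Amp\`ere estimate for the poles of a bivector and on a uniform bound for log discrepancies of sub-pairs.
\end{abstract}

\maketitle

\section*{Introduction}

This paper is about the birational geometry of deformation quantization. Let $X$ be a smooth projective Poisson variety over $\C$ with $H^1(X,\OO_X)=H^2(X,\OO_X)=0$. As Kontsevich explained in \cite{K01}, a formality theorem deforms $\OO_X$ to a sheaf of noncommutative $\C[[\hbar]]$-algebras. The global meromorphic sections of this sheaf form a discretely valued skew field $K_\hbar(X)$ with residue field $K=\C(X)$. We call it the \emph{quantum function field}. Its completion is $K((\hbar))$ with a star product, and depends only on the Poisson field $K$. The dense subfield $K_\hbar(X)$, however, is cut out by means of $X$.

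Take $X=\P^{2r}$ with the constant symplectic bracket of $\A^{2r}$. Then $K_\hbar(X)$ is the skew field of fractions of the Weyl algebra over $\C((\hbar))$. A birational symplectomorphism of $\A^{2r}$ gives an automorphism of the completion, well defined up to inner ones. There is no formal reason why any representative should preserve the Weyl skew field.

Kontsevich raised the problem of whether algebraic quantization depends on the compactification \cite[\S4.1]{K01}. It lies behind the conjecture of Belov-Kanel and Kontsevich on automorphisms of the Weyl algebra \cite{BK}, and a birational conjecture for tori is made in \cite{K09}. For surfaces there is a noncommutative birational geometry, due to Van den Bergh \cite{VdB} and Rains \cite{Ra} among others. In higher dimension, Dodd has quantized polynomial symplectomorphisms to Morita self-equivalences of the Weyl algebra \cite{Do}.

We solve the problem for skew fields. \emph{Every birational Poisson map $X\dashrightarrow Y$ between varieties as above induces a canonical isomorphism between $K_\hbar(X)$ and $K_\hbar(Y)$. It lifts the given isomorphism of function fields and is compatible with composition} (Theorem \ref{thm-main}). The bracket may have any rank and may degenerate in any way. The case of the Weyl skew field is Corollary \ref{cor-weyl}.

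The main difficulty is that a birational Poisson map cannot in general be resolved by Poisson morphisms, because brackets acquire poles under blow-ups \cite{Po,LMPZ}. Our first step is to connect $X$ and $Y$ by a zigzag of birational morphisms between Poisson varieties of klt type (Theorem \ref{thm-chain}). These varieties are log canonical models. To see that the bracket is regular on them, we bound its poles in terms of log discrepancies (Proposition \ref{prop-poles}). That bound has an error term, which we control by extending a theorem of Birkar to boundaries with a negative part (Proposition \ref{prop-uniform}).

The second step is to carry the quantization along the zigzag. Terminal singularities are quotients of hypersurface singularities in codimension three, and this suffices to quantize their structure sheaves. Comparing two models then comes down to one blow-up in codimension two (Lemma \ref{lem-blowup}).

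We work with Pridham's form of the formality theorem \cite{Pr}, for an arbitrary even associator, since it covers local complete intersections. We do not compare it with Kontsevich's graph formula. Nor do we treat the filtered subalgebras that \cite{K01} attaches to affine open subsets.

\section{Poisson models}

Let $K$ be a function field of dimension $n\geq 2$ over $\C$ with a Poisson bivector $\pi$. A \emph{model} is a normal projective variety with function field $K$. The letter $F$ stands for a prime divisor on some model, identified with its valuation $\ord_F$. We write $p_F\geq 0$ for the order of the pole of $\pi$ along $F$. A model $Z$ is a \emph{Poisson model} if $p_F=0$ for all $F$ lying on $Z$. It is \emph{of klt type} if $(Z,\Delta)$ is klt for some $\Delta\geq0$. Such models are Cohen--Macaulay with rational singularities \cite[Theorem 5.22]{KM}.

\subsection{Big divisors}
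Fix a smooth model $W$. Let $a(F)$ be the log discrepancy of $F$ over $W$, and put $a(F,B)=a(F)-\ord_FB$ for a $\Q$-divisor $B$ on $W$. If $B$ is effective with multiplicity at most $C$ at every point, then
\begin{equation}\label{eq-izumi}
\ord_FB\leq C\,a(F).
\end{equation}
For a big $\Q$-divisor $L$ we put $\sigma_F(L)=\inf\{\ord_FB\mid 0\leq B\sim_\Q L\}$. This extends to a convex function on the big cone.

\begin{lemma}\label{lem-base}
Let $L=A+D$ with $A$ ample and $D$ effective, both integral, and let $\bb_m$ be the base ideal of $|mL|$. If $r$ is large, then for all $m>r$ and all $F$,
$$\ord_F\bb_m\leq m\,\sigma_F(L)+r\ord_FD.$$
\end{lemma}
\begin{proof}
For large $r$, the sheaves $\OO(mL+rA)\otimes\mc{J}(\|mL\|)$ are globally generated for all $m\geq1$ \cite[11.2.13]{La}. Subadditivity gives $\ord_F\mc{J}(\|mL\|)\leq m\sigma_F(L)$. Now use $mL+rA=(m+r)L-rD$.
\end{proof}

\begin{condition}\label{cond}
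We have $L=A+D$ for an ample $\Q$-divisor $A$ and an effective $\Q$-divisor $D$. The bivector $\pi$ is regular outside $D$, and $\vol(L+sD)=\vol(L)$ for all $s\geq0$.
\end{condition}

The next lemma is a Fujita approximation with control of the relative canonical divisor. Approximations of this kind were proposed by Li \cite{Li}; see also \cite{BJ}.

\begin{lemma}\label{lem-fujita}
Assume Condition \ref{cond}. There are smooth models $g_m:W_m\to W$ and decompositions $g_m^*L=M_m+E_m$, with $M_m$ ample and $E_m$ effective, such that
$$M_m^n\to\vol(L),\qquad M_m^{n-1}\cdot(E_m+\Pi_m)\to0.$$
Here $\Pi_m$ is the divisor of poles of $\pi$ on $W_m$. We may require the $W_m$ to dominate a given model and to be log resolutions of a given divisor.
\end{lemma}
\begin{proof}
We may assume that $A$ and $D$ are integral. Let $g:W_m\to W$ be a log resolution of $\bb_m$ with the additional properties. Let $mM$ and $mE$ be the moving and the fixed part of $g^*|mL|$, so that $E\leq g^*D$ for large $m$. It suffices to treat this decomposition, since a small perturbation makes $M$ ample. Along a subsequence, $M^n\to\vol(L)$ \cite[11.4.7]{La}. Below, $C$ denotes constants independent of $m$.

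Write $D\sim H_1-H_2$ with $H_i$ ample. Siu's inequality \cite[2.2.15]{La}, applied to $M+sg^*H_1$ and $sg^*H_2$, gives
$$\vol(L)\geq\vol(M+sg^*D)\geq M^n+ns\,M^{n-1}\cdot g^*D-Cs^2\qquad(0<s\leq1).$$
Hence $M^{n-1}\cdot g^*D\to0$. Viewing $\pi$ as an $(n-2)$-form with values in $-K_W$, we see that $\Pi_m\leq Cg^*D+K_{W_m/W}$. It remains to show $a(F)\leq C\ord_FD$ for every exceptional $F$ with $M^{n-1}\cdot F>0$. Such an $F$ lies over $D$, because elsewhere the morphism given by $|mM|$ factors through $W$.

Take $r$ as in Lemma \ref{lem-base} and such that $T_W(rA)$ is globally generated. Choose $s_0,\dots,s_{n-1}\in H^0(mL)$ of order $\ord_F\bb_m$ along $F$ such that the functions $u_i=s_i/s_0$, $i\geq1$, are algebraically independent on $F$. Contract $s_0ds_i-s_ids_0$ with a section of $T_W(rA)$ and multiply by the equation of $rD$. The result is a section of $(2m+r)L$, so its order is at least
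$$2m\sigma_F(L)\geq2\ord_F\bb_m-2r\ord_FD.$$
Therefore the coefficients of $du_i$ in local coordinates $x_1,\dots,x_n$ of $W$ have order at least $-3r\ord_FD$. If $y$ is a local equation of $D$, it follows that
$$\frac{dy}{y}\wedge du_1\wedge\dots\wedge du_{n-1}=h\,dx_1\wedge\dots\wedge dx_n,\qquad \ord_Fh\geq-3rn\ord_FD.$$
The left side has a pole of order exactly one along $F$. Thus $a(F)=-\ord_Fh\leq3rn\ord_FD$.
\end{proof}

\subsection{The poles of $\pi$}
We need two results on Monge--Amp\`ere equations.
\begin{enumerate}
\item[(MA1)] Let $(Y,\kappa)$ be a compact K\"ahler manifold and $\alpha$ a K\"ahler class. Let $\nu=e^{\chi^+-\chi^-}\kappa^n$ have mass $\alpha^n$, where $\chi^\pm$ are quasi-psh and $e^{-\chi^-}\in L^p$ for some $p>1$. Then there is a closed positive current $\omega\in\alpha$ with bounded potential and $\omega^n=\nu$. It satisfies $\omega\leq Ce^{-\chi^-}\kappa$, and it is a K\"ahler form where $\chi^\pm$ are smooth \cite[Appendix B]{BBEGZ}.
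\item[(MA2)] Let $\theta$ be a smooth closed $(1,1)$-form on $W$. Let $\varphi,\varphi'$ be $\theta$-psh functions with supremum $0$ and bounded difference, whose non-pluripolar Monge--Amp\`ere measures have densities in $L^p$, $p>1$. Then $|\varphi-\varphi'|$ is bounded in terms of $W$, $\theta$, $p$, an upper bound for the $L^p$-norms, and a positive lower bound for the mass \cite[\S\S3--4]{DDL}.
\end{enumerate}

\begin{proposition}\label{prop-poles}
Assume Condition \ref{cond}. Let $B^+\sim_\Q L$ and $B^-\sim_\Q K_W+L$ be effective, put $B=B^+-B^-$, and suppose that $a(F,B)>0$ for all $F$. Then, for all $F$,
$$p_F<a(F,B)+2\bigl(\ord_FB^+-\sigma_F(L)\bigr).$$
\end{proposition}

The proof uses the Bochner formula, a weight as in \cite{Pa}, and an auxiliary Monge--Amp\`ere equation in the manner of \cite{GPT}.

\begin{proof}
We may assume $\pi\neq0$. Fix a smooth model $W_0\to W$ on which $F$ lies, and a K\"ahler form $\beta$ on it. Take $W_m$ as in Lemma \ref{lem-fujita}, dominating $W_0$ and a log resolution of $B^++B^-$. Let $\kappa_m$ be a K\"ahler form on $W_m$, and let $\Sigma_m$ be the support of $E_m+\Pi_m+K_{W_m/W}+g_m^*(B^++B^-)$. For an effective $\Q$-divisor $G$ we write $\log|G|^2$ for the logarithm of the squared norm of its equation in some smooth metric. Constants without an index $m$ are independent of $m$.

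\emph{Step 1: the metrics.} Put $\lambda=\log|B^+|^2$, so that $\theta=[B^+]-dd^c\lambda$ is a smooth form in $c_1(L)$. There is a rational $k$-canonical form $s$ with divisor $-kB$. The measure $\mu=|s|^{2/k}$ has density in $L^p(W)$ for some $p>1$. We normalize its mass to be one.

Let $\rho$ be a smooth function on $W_m$ with $0<\rho\leq4^n$ and $\int\rho\,d\mu=1$. The positive part of the crepant pullback of $B$ has normal crossings, has coefficients less than one, and is at most $g_m^*B^+$. So (MA1) gives $\omega_\rho\in c_1(M_m)$, K\"ahler outside $\Sigma_m$, with
$$\omega_\rho^n=(M_m^n)\,\rho\mu,\qquad\omega_\rho\leq C_{m,\rho}\,e^{-\lambda}\kappa_m.$$
Write $\omega_\rho+[E_m]=g_m^*(\theta+dd^c\varphi_\rho)$ with $\sup\varphi_\rho=0$. Then $\varphi_\rho-\log|E_m|^2$ is bounded. Put $\omega=\omega_1$ and $\varphi=\varphi_1$. By (MA2), $|\varphi_\rho-\varphi|\leq C_0$ for all large $m$ and all $\rho$.

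Outside $\Sigma_m$ the metric $\omega$ is Ricci-flat, so $\log|\pi|_\omega^2$ is subharmonic for $\Delta=\tr_\omega dd^c$. Also $dd^c(\lambda-\varphi)=-\omega$ there. Hence the function $w=\log|\pi|^2_\omega+2(\lambda-\varphi)$ satisfies
\begin{equation}\label{eq-w}
\Delta w\geq-2n,\qquad w\leq C_m-\log|\Pi_m+2E_m|^2.
\end{equation}

\emph{Step 2: a barrier.} We have $w\leq\log|\pi|^2_\beta+2\log\tr_\beta\omega+2(\lambda-\varphi)+C$. The integrals $\int\omega\wedge\beta^{n-1}\leq L\cdot\beta^{n-1}$ and $\int|\varphi|\beta^n$ are bounded independently of $m$, and $\mu$ is absolutely continuous. Therefore there is $R$ with $\mu\{w\geq R\}<4^{-n}$ for all $m$. Choose $\rho$ equal to $4^n$ on the closed set $\{w\geq R\}\cup\Sigma_m$, and put
$$u=\max(w+\varphi_\rho-\varphi,\ R+C_0),\qquad U_m=\{u>R+C_0\}.$$
On $U_m$ we have $w>R$. So $\tr_\omega\omega_\rho\geq4n$ there, by the inequality of arithmetic and geometric means, and $\Delta u\geq-2n+4n-n=n$. In particular $u$ is subharmonic on $W_m\setminus\Sigma_m$.

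\emph{Step 3: $\mu(U_m)\to0$.} For rational $\delta>0$ put $G=\Pi_m+2E_m+\delta\Sigma_m$ and $\ell=-\log|G|^2$. By \eqref{eq-w}, for every $N$ the function $\max(u,\ell-N)$ equals $\ell-N$ near $\Sigma_m$. Outside $\Sigma_m$, the form $dd^c\ell$ is the restriction of a smooth representative of $c_1(G)$. Since $\omega$ has bounded potential, Stokes' theorem gives
$$\int_{W_m\setminus\Sigma_m}dd^c\max(u,\ell-N)\wedge\omega^{n-1}=\int_{W_m\setminus\Sigma_m}dd^c\ell\wedge\omega^{n-1}=G\cdot M_m^{n-1}.$$
The measure on the left equals $dd^cu\wedge\omega^{n-1}$ on the open set $\{u>\ell-N\}$. Everywhere it is bounded below by a multiple of the finite measure $-\kappa_m\wedge\omega^{n-1}$, uniformly in $N$. Letting $N\to\infty$ and then $\delta\to0$, we get
$$(M_m^n)\,\mu(U_m)\leq\int_{W_m\setminus\Sigma_m}dd^cu\wedge\omega^{n-1}\leq(\Pi_m+2E_m)\cdot M_m^{n-1}\to0.$$

\emph{Step 4: integration.} Diagonalizing $\omega$ with respect to $\beta$ shows that $|\pi|^2_\beta\,\omega^n\leq C|\pi|^2_\omega\,\omega^{n-2}\wedge\beta^2$. Since $w\leq R+2C_0$ outside $U_m$, this implies
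$$\int_{W_m\setminus U_m}|\pi|_\beta^2\,e^{2(\lambda-\varphi)}d\mu\leq C\,M_m^{n-2}\cdot\beta^2\leq C'.$$
Put $\sigma=\sigma_F(L)$. As $\ord_FE_m\geq\sigma$, the functions $\varphi-\sigma\log|F|^2$ on $W_0$ are quasi-psh with respect to one fixed form. They are bounded in $L^1$, hence uniformly bounded above. Fatou's lemma now shows that
$$|\pi|^2_\beta\,e^{2\lambda-2\sigma\log|F|^2}\in L^1(\mu).$$
Near a general point of $F=\{z=0\}$, this says that $|z|^{2(e-1)}$ is integrable for $e=-p_F+2(\ord_FB^+-\sigma)+a(F,B)$, at least if $p_F>0$. Hence $e>0$. For $p_F=0$ the claim is trivial.
\end{proof}

\subsection{}
We can now factor birational Poisson maps.

\begin{thm}\label{thm-chain}
Let $X$ and $Y$ be terminal Poisson models. There are birational morphisms between Poisson models of klt type
$$X=Z_0\leftarrow Z_1\rightarrow Z_2\leftarrow\dots\rightarrow Z_{2l}=Y$$
and an index $j$ such that every prime divisor on $X$ lies on $Z_0,\dots,Z_j$, and every prime divisor on $Y$ lies on $Z_j,\dots,Z_{2l}$.
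\end{thm}
\begin{proof}
\emph{Step 1: a path of divisors.} Let $W$ be a smooth model with morphisms $p:W\to X$ and $q:W\to Y$. Choose ample divisors $H_X,H_W,H_Y$ such that $K_X+H_X$, $K_W+H_W$ and $K_Y+H_Y$ are ample. Put $A_0=p^*H_X$, $A_{1/2}=H_W$, $A_1=q^*H_Y$, and define $A_\tau$ for $\tau\in[0,1]\cap\Q$ by linear interpolation.

Choose a Cartier divisor $G$ on $X$ with $p^*G\geq A_\tau$ for all $\tau$. Let $D$ be a divisor supported on the poles of $\pi$ in $W$. We take its coefficient at each pole to be at least one and at least that of every $p^*G-A_\tau$. Note that $D$ is exceptional over $X$ and $Y$. If $\operatorname{div}(h)+A_\tau+sD\geq0$ for some $h\in K^\times\otimes\Q$, then $\operatorname{div}(h)+G\geq0$ on $X$, and therefore $\operatorname{div}(h)+A_\tau+D\geq0$. Put $L_\tau=A_\tau+2D$. We conclude that $L_\tau$ satisfies Condition \ref{cond} for $0<\tau<1$, and that every effective divisor $\Q$-linearly equivalent to $L_\tau$ contains $D$.

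The classes $L_\tau$ and $K_W+L_\tau$ are bounded. Let $t>0$ be the constant that Proposition \ref{prop-uniform} provides for these classes and $\epsilon=1/2$.

\emph{Step 2: approximation.} We claim that there are a smooth model $g:W'\to W$ and decompositions $g^*L_\tau=M_\tau+E_\tau$, piecewise linear in $\tau$, with $M_\tau$ semiample and
\begin{equation}\label{eq-approx}
0\leq E_\tau\leq2g^*D,\qquad\ord_FE_\tau\leq\sigma_F(L_\tau)+\tfrac t2\,a(F)\quad\text{for all }F.
\end{equation}
For a single $\tau$, take the moving and the fixed part of $|mL_\tau|$, divided by $m$. By Lemma \ref{lem-base} and \eqref{eq-izumi}, they satisfy \eqref{eq-approx} with $t/4$ in place of $t/2$ once $m$ is large and divisible. By \eqref{eq-izumi} again, the convex functions $\sigma_F/a(F)$ are uniformly bounded near our path in the big cone. They are therefore uniformly Lipschitz along the path. So it suffices to make this choice at the points of a fine subdivision, pass to a common resolution, and interpolate. Note that $M_0=g^*A_0$ and $M_1=g^*A_1$.

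\emph{Step 3: the models.} We may assume that the reduced divisor of poles of $\pi$ on $W'$ has simple normal crossings. Let $\Theta$ be one half of it, and put
$$N_\tau=K_{W'}+\Theta+M_\tau=g^*(K_W+A_\tau)+K_{W'/W}+\Theta+(2g^*D-E_\tau).$$
For $\tau\leq1/2$, this is the pullback of an ample divisor from $X$ or $W$, plus an effective divisor exceptional over $X$. Hence $N_\tau$ is big. As $M_\tau$ is big and semiample, $N_\tau$ is equivalent to the log canonical divisor of a klt pair with big boundary. By \cite[Theorem 1.2, Corollary 1.1.5]{BCHM}, its log canonical model $Z(\tau)$ exists and is of klt type. Moreover, $[0,1]$ has a finite rational subdivision such that $Z(\tau)$ is constant on each open interval and maps to the models at both end points. We include $1/2$ in the subdivision. The description of $N_\tau$ shows that $Z(0)=X$, and that every prime divisor on $X$ lies on $Z(\tau)$ for $\tau\leq1/2$. The same holds for $Y$ and $\tau\geq1/2$.

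\emph{Step 4: the models are Poisson.} Suppose that $F$ lies on $Z(\tau)$, $0<\tau<1$, and that $p_F\geq1$. Then $F$ lies on $W'$, and there is an effective $\Gamma\sim_\Q N_\tau$ not containing $F$. Let $M'\sim_\Q M_\tau$ be general with coefficients at most $1/2$. Put
$$B^+=g_*(M'+E_\tau)\sim_\Q L_\tau,\qquad B^-=g_*(\Gamma+E_\tau-\Theta)\sim_\Q K_W+L_\tau.$$
By Step 1 we have $g_*E_\tau\geq D\geq g_*\Theta$, so $B^-$ is effective. The crepant pullback of $B=B^+-B^-$ is $\Theta+M'-\Gamma$. Thus all log discrepancies of $B$ are at least $1/2$, and $a(F,B)=1/2$. Proposition \ref{prop-uniform} gives $a(F)\leq1/(2t)$. Since $\ord_FB^+=\ord_FE_\tau$, Proposition \ref{prop-poles} and \eqref{eq-approx} yield
$$p_F<\tfrac12+t\,a(F)\leq1,$$
a contradiction.
\end{proof}

The following lemma is familiar for symplectic singularities.

\begin{lemma}\label{lem-terminal}
Every Poisson model $Z$ of klt type is dominated by a terminal Poisson model.
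\end{lemma}
\begin{proof}
We apply \cite[Corollary 1.4.3]{BCHM} twice. After a small modification, $Z$ is $\Q$-factorial and klt. Extracting all exceptional $F$ with log discrepancy $a_Z(F)\leq1$ then gives a terminal model. We have to show $p_F=0$ for these $F$.

Let $\widetilde Z$ be a local index one cover, $\Omega$ a generator of its canonical sheaf, and $\widetilde F$ a divisor over $F$ with ramification index $e$. Then $\Omega$ vanishes to order $e\,a_Z(F)-1\leq e-1$ along $\widetilde F$. Reflexive differential forms on a klt variety extend to any resolution \cite[Theorem 1.4]{GKKP}. This applies to $\iota_\pi\Omega$, so the pole of $\pi$ along $\widetilde F$ has order at most $e-1$. A pole along $F$ would produce one of order at least $e$.
\end{proof}

\section{Quantum function fields}

From now on we assume that $H^1(\OO)=H^2(\OO)=0$ on a smooth model of $K$. The same then holds on every model of klt type.

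\subsection{Quantization}
A \emph{deformation} of $\OO_V$ is an $\hbar$-complete, $\hbar$-torsion free sheaf of algebras $\mc{A}$ with $\mc{A}/\hbar=\OO_V$. A \emph{quantization} of a Poisson scheme or stack $V$ is an algebroid stack $\mc{C}$, with $\mc{C}/\hbar$ identified with the stack of line bundles, whose endomorphism sheaves are deformations satisfying $[f,g]\equiv\hbar\{f,g\}$ modulo $\hbar^2$. We fix an even Drinfeld associator.

\begin{thm}[Pridham {\cite[\S2]{Pr}}]\label{thm-pridham}
Let $R$ be $\C$ or $\C[t]$. Let $V$ be a Deligne--Mumford stack which is a flat local complete intersection over $R$, with an $R$-linear Poisson bracket. Then $V$ has an $R[[\hbar]]$-linear quantization $\mc{C}_V$, functorial for \'etale Poisson morphisms.
\end{thm}

We need one more property. For a smooth variety $V$, the quantization of $V\times\A^1$ over $\C[t]$ is the completed scalar extension of $\mc{C}_V$, naturally in $V$. Indeed, by \cite[\S1]{Pr} the formality morphism is, up to a contractible choice, the only equivalence of involutively filtered algebras inducing the identity on associated graded objects. Scalar extension preserves this description.

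A \emph{lift} on $V$ is a global object $P$ of $\mc{C}_V$ with an identification $P/\hbar=\OO_V$. At each order in $\hbar$, obstructions to lifts lie in $H^2(V,\OO)$, and obstructions to isomorphisms between lifts lie in $H^1(V,\OO)$. If $V$ is normal, induction on the order shows that sections of a deformation, and isomorphisms between lifts, extend uniquely across codimension two.

\begin{proposition}\label{prop-lift}
If $T$ is a terminal Poisson model, then $T_{\rm reg}$ carries a lift $P_T$, unique up to isomorphism. If $T\to Z$ is a morphism to a model of klt type, then the direct image of $\sEnd(P_T)$ on $Z$ is a deformation of $\OO_Z$.
\end{proposition}
\begin{proof}
The local index one covers of $T$ form a Deligne--Mumford stack $\mathfrak T$ with coarse space $T$. It is normal and agrees with $T$ over $T_{\rm reg}$, so it is Poisson. Its charts are Gorenstein and terminal. In dimension three such singularities are hypersurface singularities \cite[Corollary 5.38]{KM}. Cutting with general hyperplanes, we find an open $T^\circ\subset T$, with complement of codimension at least four, over which $\mathfrak T$ is a local complete intersection. As $T$ is Cohen--Macaulay,
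$$H^2(\mathfrak T|_{T^\circ},\OO)=H^2(T^\circ,\OO)=H^2(T,\OO)=0.$$
Hence $\mathfrak T|_{T^\circ}$ has a lift, which we restrict to $T_{\rm reg}$.

The singular locus of $T$ has codimension at least three. So $H^1(T_{\rm reg},\OO)=0$, which gives uniqueness. For the same reason, and because the singularities are rational, the map $h:T_{\rm reg}\to Z$ satisfies $h_*\OO=\OO_Z$ and $R^1h_*\OO=0$. This implies the last claim.
\end{proof}

We write $\mc{A}_T$ for the deformation of $\OO_T$ obtained in this way.

\subsection{}
Let $\mc{A}$ be a deformation of $\OO_Z$ for a model $Z$ with generic point $\eta$. For an affine open $V\subset Z$, the ring $\mc{A}(V)$ is complete with reduction $\OO(V)$, so it is a noetherian domain. Its skew field of fractions is contained in the skew field $\mc{K}=(\varprojlim_k(\mc{A}/\hbar^k)_\eta)[\hbar^{-1}]$. For coherent $\mc{A}$-modules we refer to \cite[Chapter 1]{KS}.

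\begin{definition}
The \emph{quantum function field} $K_\hbar(Z,\mc{A})$ consists of those $u\in\mc{K}$ for which $Z$ is covered by affine opens $V$ with $u\in\Frac\mc{A}(V)$. For a terminal Poisson model $T$ we put $K_\hbar(T)=K_\hbar(T,\mc{A}_T)$.
\end{definition}

Each $u\in K_\hbar(Z,\mc{A})$ has a left ideal of denominators $\mc{I}_u=\{c\in\mc{A}\mid cu\in\mc{A}\}$. Locally $u=ab^{-1}$, and $\mc{I}_u$ is the kernel of $\mc{A}\to\mc{A}/\mc{A}b$, $c\mapsto ca$. So $\mc{I}_u$ is coherent, and it is nonzero by the Ore condition. If $k$ is maximal with $\mc{I}_u\subset\hbar^k\mc{A}$, then $\mc{I}_u/\hbar$ maps nontrivially to $\hbar^k\mc{A}/\hbar^{k+1}\mc{A}=\OO_Z$. Thus $\mc{I}_u/\hbar$ is a coherent $\OO_Z$-module of positive rank.

\begin{remark}\label{rem-ratios}
Let $X$ be a smooth Poisson model with an ample bundle $\OO(1)$. Since $H^2(X,\OO)=0$, each $\OO(j)$ is the reduction of an object $P_j$ of $\mc{C}_X$, where $P_0=P_X$. For $j\gg0$, the module $\Hom(P_0,P_j)$ reduces onto $H^0(X,\OO(j))$. Serre vanishing for $(\mc{I}_u/\hbar)(j)$ shows that $K_\hbar(X)$ consists exactly of the fractions $c^{-1}c'$ with $c,c'\in\Hom(P_0,P_j)$ for some $j$. So it is the skew field of homogeneous fractions of the quantized coordinate algebra, and its residue field is $K$.
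\end{remark}

\begin{lemma}\label{lem-push}
Let $f:T\to Z$ be a morphism of models and $\mc{A}$ a deformation of $\OO_T$. If $f_*\mc{A}$ is a deformation of $\OO_Z$, then $K_\hbar(Z,f_*\mc{A})=K_\hbar(T,\mc{A})$.
\end{lemma}
\begin{proof}
The inclusion from left to right is clear. Let $u\in K_\hbar(T,\mc{A})$, put $\mc{I}=\mc{I}_u$, and let $V\subset Z$ be affine. It suffices to find a nonzero section of $\mc{I}$ over $f^{-1}V$. All cohomology will be taken over $f^{-1}V$.

Let $N_k\subset H^0(\mc{I}/\hbar)$ be the image of $H^0(\mc{I}/\hbar^k)$. Let $B_k\subset H^1(\mc{I}/\hbar)$ be the kernel of the map to $H^1(\mc{I}/\hbar^k)$ given by $\hbar^{k-1}$. These are $\OO(V)$-submodules, and the connecting map gives $N_k/N_{k+1}\cong B_{k+1}/B_k$. Now $H^1(\mc{I}/\hbar)$ is finitely generated and torsion, while $N_1$ has positive rank. Hence the $N_k$ stabilize at a nonzero module.

The image of $H^0(\mc{I}/\hbar^{k+j})$ in $H^0(\mc{I}/\hbar^j)$ has graded pieces $N_{k+1},\dots,N_{k+j}$, so it also stabilizes as $k\to\infty$. Therefore every element of $\bigcap_kN_k$ lifts to $\varprojlim H^0(\mc{I}/\hbar^k)=H^0(\mc{I})$.
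\end{proof}

\subsection{}
Quantization is not functorial for arbitrary Poisson morphisms. The following case is all we need.

\begin{lemma}\label{lem-blowup}
Let $V$ be a smooth Poisson variety and $S\subset V$ a smooth closed subvariety of codimension two. Suppose that the bracket is regular on the blow-up $\widetilde V$. Then, for every lift $\widetilde P$ on $\widetilde V$, the restriction to $U=V\setminus S$ extends to a lift on $V$.
\end{lemma}
\begin{proof}
Extensions are unique, so we may assume that $V$ is affine and that $S$ is irreducible with ideal $I=(x,y)$. Let $P$ be a lift on $V$. Every automorphism of $P/\hbar^k$ over $U$ extends to $V$ and lifts to $P$. Hence the obstruction to extending an isomorphism $P|_U\cong\widetilde P|_U$ from $\hbar^k$ to $\hbar^{k+1}$ does not depend on that isomorphism. If $P|_U$ and $\widetilde P|_U$ are not isomorphic, we thus have a well defined first obstruction
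$$0\neq c\in H^1(U,\OO)=H^2_S(V,\OO),$$
occurring at some order $k$. The module $H^2_S(V,\OO)$ is filtered by the annihilators of the powers of $I$. The associated graded module is free over $\OO(S)$ with basis $x^{-i}y^{-j}$, $i,j\geq1$. In particular, $c$ remains nonzero if we shrink $V$ around the generic point of $S$.

The Hamiltonian vector field of a function on $V$ is regular on $\widetilde V$, hence tangent to $S$. So $\{\OO,I\}\subset I$, and $I/I^2$ is a Lie algebra of rank two over $\OO(S)$.

\emph{Case 1: this Lie algebra is not abelian.} After shrinking $V$, we can choose $x,y$ with $\{y,x\}\equiv x\bmod I^2$. Then $\{y,-\}$ acts on the graded module $\OO(S)$-linearly and multiplies $x^{-i}y^{-j}$ by $-i$. Hence $\{y,c\}\neq0$.

On the other hand, put $\mc{A}=\sEnd(P)$ and describe $\widetilde P|_U$ by transition functions $1+\hbar^kc_{\alpha\beta}+\cdots$ in $\mc{A}$. Since $H^1(\widetilde V,\OO)=0$, the function $y$ lifts to an endomorphism of $\widetilde P$. This gives local lifts $y_\alpha\in\mc{A}$ of $y$ with
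$$y_\alpha-y_\beta\equiv\hbar^{k+1}\{c_{\alpha\beta},y\}\mod\hbar^{k+2}.$$
Modulo $\hbar^{k+1}$ they glue to a section over $U$, which comes from some $\hat y\in\mc{A}(V)$. The cochain $(y_\alpha-\hat y)/\hbar^{k+1}$ shows that $\{y,c\}=0$, a contradiction.

\emph{Case 2: $\{I,I\}\subset I^2$.} Consider the deformation to the normal cone
$$\mc{V}=\operatorname{Spec}\OO(V)[t,x/t,y/t].$$
It is smooth and Poisson over $\C[t]$. The ideal $J=(x/t,y/t)$ of $\mc{S}=S\times\A^1$ satisfies $\{\OO,J\}\subset J$ and $\{J,J\}\subset J^2$. So the blow-up of $\mc{S}$ is smooth and Poisson over $\C[t]$ as well. Both schemes have $H^1(\OO)=H^2(\OO)=0$, also after inverting $t$. Thus both carry lifts, which become the scalar extensions of $P$ and $\widetilde P$ over $t\neq0$.

The first obstruction to an isomorphism between these lifts outside $\mc{S}$ lies in $H^2_{\mc{S}}(\mc{V},\OO)$. This module has no $t$-torsion, so it embeds in $H^2_S(V,\OO)[t^{\pm1}]$, and the obstruction must be the constant $c$. But the image of the embedding is spanned over $\OO(V)[t]$ by the classes $(x/t)^{-i}(y/t)^{-j}$ with $i,j\geq1$. It lies in $t^2H^2_S(V,\OO)[t]$. Hence $c=0$, a contradiction.
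\end{proof}

\subsection{}
By Theorem \ref{thm-pridham}, the completed stalk of $\mc{C}_T$ at the generic point depends only on $K$. Likewise, the completed stalk at the generic point of a divisor $F$ on $T$ depends only on $F$. A \emph{generic isomorphism} $P_T\dashrightarrow P_{T'}$ is an isomorphism of lifts in the first stalk. If $F$ lies on $T$ and on $T'$, we call it \emph{regular along $F$} when it comes from the second.

\begin{proposition}\label{prop-compare}
Let $T\to Z\leftarrow T'$ be morphisms of Poisson models, with $T,T'$ terminal and $Z$ of klt type. There is a generic isomorphism $P_T\dashrightarrow P_{T'}$ which is regular along all prime divisors on $Z$ and carries $K_\hbar(T)$ onto $K_\hbar(T')$.
\end{proposition}
\begin{proof}
Let $z\in Z$ be a point of codimension two. Over the normal surface $\operatorname{Spec}\OO_{Z,z}$, both $T$ and $T'$ are regular. So both arise from its minimal resolution by blowing up closed points. We spread this out at the finitely many $z$ over which one of the two maps is not an isomorphism. We obtain an open $Z^\circ\subset Z$, with complement of codimension at least three, and a resolution $Z^\flat\to Z^\circ$, such that $T|_{Z^\circ}$ and $T'|_{Z^\circ}$ arise from $Z^\flat$ by successive blow-ups in smooth centres of codimension two. All intermediate varieties are Poisson, because their divisors lie on $T$ or $T'$.

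By Lemma \ref{lem-blowup}, each of $P_T$ and $P_{T'}$ gives a lift on $Z^\flat$. Since $Z$ is Cohen--Macaulay with rational singularities,
$$H^1(Z^\flat,\OO)=H^1(Z^\circ,\OO)=H^1(Z,\OO)=0.$$
So the two lifts are isomorphic. This identifies $P_T$ and $P_{T'}$ over an open subset of $Z$ whose complement has codimension at least two. By Proposition \ref{prop-lift}, the direct images of $\mc{A}_T$ and $\mc{A}_{T'}$ are deformations of $\OO_Z$, so they are identified on all of $Z$. We conclude by Lemma \ref{lem-push}.
\end{proof}

\begin{thm}\label{thm-main}
For any two terminal Poisson models $X$ and $Y$, in particular for any two smooth ones, there is a canonical isomorphism of valued skew fields over $\C((\hbar))$
$$\iota_{YX}:K_\hbar(X)\to K_\hbar(Y)$$
that reduces to the identity of $K$. These isomorphisms satisfy $\iota_{ZY}\circ\iota_{YX}=\iota_{ZX}$ and are natural for isomorphisms of Poisson fields. Consequently, the group of Poisson $\C$-automorphisms of $K$ acts on $K_\hbar(X)$, lifting its action on $K$.
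\end{thm}
\begin{proof}
For terminal Poisson models, write $X\preceq Y$ if every prime divisor on $X$ lies on $Y$. Applying Lemma \ref{lem-terminal} to the model $Z_j$ of Theorem \ref{thm-chain}, we see that this preorder is directed.

Suppose $X\preceq Y$, and take a chain as in Theorem \ref{thm-chain}. Every prime divisor on $X$ then lies on every $Z_i$. For odd $i$ choose a terminal Poisson model $T_i\to Z_i$, and put $T_{-1}=X$, $T_{2l+1}=Y$. Apply Proposition \ref{prop-compare} to $T_{i-1}\to Z_i\leftarrow T_{i+1}$ for each even $i$, and compose. We get a generic isomorphism $P_X\dashrightarrow P_Y$ that is regular along all prime divisors on $X$ and carries $K_\hbar(X)$ onto $K_\hbar(Y)$.

This regularity determines it up to a scalar. Indeed, a generic endomorphism of $P_X$ that is regular along all prime divisors on $X$ is constant modulo $\hbar$. Subtracting the constant, dividing by $\hbar$ and repeating shows that it lies in $\C[[\hbar]]$. Therefore the induced map $\iota_{YX}$ is independent of all choices, and it is transitive for $X\preceq Y\preceq Z$.

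In general, choose $T\succeq X,Y$ and put $\iota_{YX}=\iota_{TY}^{-1}\circ\iota_{TX}$. Since $\preceq$ is directed, this is independent of $T$ and transitive. Naturality follows from Theorem \ref{thm-pridham} and the uniqueness just shown.
\end{proof}

\begin{corollary}\label{cor-weyl}
The group of birational symplectomorphisms of $\A^{2r}$ acts faithfully on the skew field of fractions of the $r$-th Weyl algebra over $\C((\hbar))$. The action lifts the one on rational functions.
\end{corollary}
\begin{proof}
We have to identify $K_\hbar(\P^{2r})$. Let $V$ be the symplectic space of linear functions on $\A^{2r}$. Let $G=Q_8^r\rtimes S_r\subset\operatorname{Sp}(V)$, where the quaternion group $Q_8$ acts on each summand of $V=\bigoplus V_i$, $V_i=\C^2$. Then $-1\in G$, the representation $V$ is irreducible, and $(\Lambda^2V)^G$ is a line. Moreover $\Hom_G(\Lambda^2V,S^2V)=0$. Indeed, the only common constituents under $Q_8^r$ are the $V_i\otimes V_j$, $i<j$, and the transposition $(ij)$ acts on their two copies with opposite signs.

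By Theorem \ref{thm-pridham} for $[\P^{2r}/G]$, we can choose the objects $P_j$ of Remark \ref{rem-ratios} equivariantly. Choose equivariant isomorphisms $\Hom(P_j,P_{j+1})\cong(V\oplus\C)[[\hbar]]$ lifting the standard ones. Write $v_j$ and $z_j$ for the elements corresponding to $v\in V$ and $1\in\C$. The kernel of the composition map onto $\Hom(P_j,P_{j+2})$ is the graph of a $G$-map from $\Lambda^2(V\oplus\C)[[\hbar]]$ to $\hbar S^2(V\oplus\C)[[\hbar]]$. Therefore
$$v_{j+1}z_j=\lambda_j\,z_{j+1}v_j,\qquad v_{j+1}w_j-w_{j+1}v_j=\mu_j\{v,w\}\,z_{j+1}z_j$$
with $\lambda_j\in1+\hbar\C[[\hbar]]$ and $\mu_j\in\hbar\C[[\hbar]]$.

Identify all $P_j$ at the generic point by means of the $z_j$. Then $v_{j+1}=\lambda_jv_j$ and $[v_0,w_0]=\lambda_0^{-1}\mu_0\{v,w\}$. The semiclassical limit forces $\lambda_0^{-1}\mu_0\equiv\hbar\bmod\hbar^2$. So the $v_0$ generate a Weyl algebra over $\C((\hbar))$. By Nakayama's lemma, $\Hom(P_0,P_j)$ consists of polynomials in the $v_0$. The claim follows from Remark \ref{rem-ratios} and Theorem \ref{thm-main}.
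\end{proof}

\section{Appendix}

\subsection{Log discrepancies of sub-pairs}

\begin{proposition}\label{prop-uniform}
Let $W$ be a smooth projective variety, $H$ a very ample divisor, $d\geq1$ an integer and $0<\epsilon\leq1/2$. There is $t>0$ with the following property. Let $B^+,B^-$ be effective $\Q$-divisors with $dH-B^\pm$ ample, and put $B=B^+-B^-$. If $a(F,B)\geq\epsilon$ for all $F$, then $a(F,B)\geq t\,a(F)$ for all $F$.
\end{proposition}

For $B^-=0$ this follows from Birkar's theorem \cite[Theorem 1.8]{Bi}, whose proof uses complements. It is related to the Jonsson--Musta\c{t}\u{a} conjecture, proved in \cite{BGM}. We use neither result. We project to a space of one dimension less and, as in the toric case \cite{He}, use Diophantine approximation.

\subsection{}
We first work on $\A^n$. A \emph{valuation} will be a positive rational multiple of some $\ord_F$ with centre on $\A^n$, or an extension of one to an algebraic extension field. We extend $a$ by homogeneity.

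An algebraic function $\gamma$, integral over $\C[x_1,\dots,x_n]$, has \emph{degree $\leq e$} if all its branches are $O((1+|x|)^e)$. An \emph{order function of degree $\leq d$} is a function of the form
$$v\mapsto\tfrac1k\min_jv(\gamma_j),$$
for finitely many nonzero integral $\gamma_j$ of degree $\leq dk$. Order functions are closed under sums, minima and nonnegative rational multiples, with the evident bounds on the degree. If an order function is Galois invariant, the $\gamma_j$ can be taken to be polynomials. Indeed, $\min_\sigma v(\sigma\gamma)=\min_iv(e_i)/i$, where $e_i$ are the elementary symmetric functions of the conjugates of $\gamma$. By \eqref{eq-izumi}, an invariant order function of degree $\leq d$ is at most $d\cdot a$.

\begin{lemma}\label{lem-affine}
For $n,d\geq1$ and $0<\epsilon\leq1/2$ there is $t>0$ with the following property. Let $\varphi,\psi$ be invariant order functions of degree $\leq d$ on $\A^n$, and put $b=a+\psi-\varphi$. If $b(\ord_F)\geq\epsilon$ for all $F$, then $b\geq t\,a$.
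\end{lemma}
\begin{proof}
We use induction on $n$. Fix $F$, and write $\varphi$ and $\psi$ with a common denominator $k\geq2$. Replace them by $v(g)/k$ and $v(f)/k$, where $g$ and $f$ are general linear combinations of the defining polynomials. This does not change $b(\ord_F)$. The hypothesis persists by Bertini's theorem on a log resolution, since $1/k\leq1-\epsilon$.

Cancel common factors of $f$ and $g$. After a linear change of coordinates and a scaling,
$$g=\prod_i(x_n-\alpha_i),\qquad f=\prod_j(x_n-\beta_j).$$
Each product has at most $dk$ factors, and the roots are integral of degree $\leq1$ over $\A^{n-1}$. The hypothesis for the factors of $g$ shows that no $\alpha_i$ is repeated more than $(1-\epsilon)k$ times.

Put $K'=\C(x_1,\dots,x_{n-1})$. If $\ord_F$ is trivial on $K'$, then $F$ lies on $\A^n$ and $b(\ord_F)\geq\epsilon=\epsilon\,a(F)$. This covers the case $n=1$.

Now let $w$ be a valuation of $\overline{K'}$, let $c\in\overline{K'}$ with $w(c)\geq0$, and let $r\in\Q_{\geq0}$. The disc $\{z\mid w(z-c)\geq r\}$ has a Gauss valuation $w_{c,r}$, which gives $x_n-c$ the weight $r$. Every valuation that is nontrivial on $K'$ is of this form, since it is residually transcendental over $K'$. We have $a(w_{c,r})=a(w)+r$, and so
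\begin{equation}\label{eq-b}
b(w_{c,r})=a(w)+r+\frac1k\sum_j\min(w(c-\beta_j),r)-\frac1k\sum_i\min(w(c-\alpha_i),r).
\end{equation}
Let $m(c,r)$ be the number of $\alpha_i$ in the disc, divided by $k$. The left derivative of \eqref{eq-b} in $r$ is at least $1-m(c,r)$, and at most $1+d$ in absolute value.

\emph{Step 1.} Put $N=\lceil2(1+d)/\epsilon\rceil$ and $\epsilon'=\epsilon/(2dN)$. We claim that $b(w_{c,r})\geq\epsilon'$ whenever $w$ restricts to some $\ord_{F'}$ on $K'$.

Decreasing $r$ decreases $b$ as long as $m(c,r)<1$. So we may assume $r=0$ or $m(c,r)\geq1$. The disc then has at most $d$ conjugates under the decomposition group of $w$. Average $c$ over its orbit under the stabilizer of the disc. The average stays in the disc, as the residue characteristic is zero. We may therefore assume that $w$ has ramification index $e\leq d$ in $K'(c)/K'$.

By Dirichlet's theorem there are integers $1\leq q\leq N$ and $p\geq0$ with $|qer-p|\leq1/N$. The valuation $qe\cdot w_{c,p/(qe)}$ takes integer values on $K'(x_n)$, so $b\geq\epsilon$ there. Hence
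$$qe\cdot b(w_{c,r})\geq\epsilon-(1+d)/N\geq\epsilon/2,$$
which proves the claim.

\emph{Step 2.} Write $\ord_F=w_{c,r}$. Let $r_0\in[0,r]$ be maximal with $m(c,r_0)\geq1-\epsilon/2$, and put $r_0=0$ if there is no such number. Then
$$b(w_{c,r})\geq b(w_{c,r_0})+\tfrac\epsilon2(r-r_0).$$
It suffices to bound $b(w_{c,r_0})$ below by a uniform multiple of $a(w)+r_0$. For $r_0=0$ the two are equal, so assume $r_0>0$.

The invariant order function $\chi(u)=k^{-2}\sum_{\alpha_i\neq\alpha_j}u(\alpha_i-\alpha_j)$ on $\A^{n-1}$ has degree $\leq d^2$. Put $m=m(c,r_0)$. Counting ordered pairs of distinct roots in the disc gives
$$\chi(w)\geq m\bigl(m-(1-\epsilon)\bigr)r_0\geq\epsilon r_0/4.$$
So $\rho=r_0\chi/\chi(w)$ has degree $\leq d_0:=4d^2/\epsilon$, and $r_0=\rho(w)\leq d_0\,a(w)$.

By \eqref{eq-b} we can write
$$b(u_{\alpha_i,\rho(u)})=a(u)+\psi_i(u)-\varphi_i(u).$$
Here $\psi_i,\varphi_i$ are order functions of degree $\leq(1+d)d_0$, permuted by the Galois group along with the $\alpha_i$. Put $l=km\geq k/2$ and
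$$\psi'=\frac1l\min_{|I|=l}\Bigl(\sum_{i\in I}\psi_i+\sum_{i\notin I}\varphi_i\Bigr),\qquad\varphi'=\frac1l\sum_i\varphi_i.$$
These are invariant order functions of degree $\leq2d(1+d)d_0$. The value of $b'=a+\psi'-\varphi'$ at $u$ is the mean of the $l$ smallest among the numbers $b(u_{\alpha_i,\rho(u)})$. Step 1 gives $b'(\ord_{F'})\geq\epsilon'$ for all $F'$. By induction, $b'\geq t'a$ for some $t'$ depending only on $n,d,\epsilon$. Since $l$ of the roots lie in the disc of $w_{c,r_0}$, we obtain
$$b(w_{c,r_0})\geq b'(w)\geq t'a(w)\geq\frac{t'}{1+d_0}\bigl(a(w)+r_0\bigr).$$
This is the required bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-uniform}]
Choose a finite morphism $W\to\P^n$ given by sections of $H$. Let $\delta$ be its degree and $R$ its ramification divisor. Enlarge $d$ so that $dH-R$ is ample too. We may assume that $F$ has its centre over a standard chart $\A^n$.

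For $G\in\{B^+,B^-,R\}$ and divisible $k$, the system $|k(dH-G)|$ is free. So $v\mapsto v(G)$ is an order function of degree $\leq d$. Let $\psi_1,\dots,\psi_\delta$ be the conjugates of $v\mapsto v(B^-)$, and $\varphi_1,\dots,\varphi_\delta$ the corresponding conjugates of $v\mapsto v(B^++R)$. Put
$$b=a_{\A^n}+\min_i\Bigl(\psi_i+\sum_{j\neq i}\varphi_j\Bigr)-\sum_j\varphi_j.$$
If $v$ is a valuation of $\C(W)$ with restriction $u$, then $a_W(v)=a_{\A^n}(u)-v(R)$. Thus $b(u)$ is the minimum of $a(v,B)$ over all extensions $v$ of $u$. Ramification indices are at most $\delta$, so $b\geq\epsilon/\delta$ on prime divisors over $\A^n$. Let $u$ be the restriction of $\ord_F$. Lemma \ref{lem-affine} gives
$$a(F,B)\geq b(u)\geq t\,a_{\A^n}(u)\geq t\,a(F),$$
as desired.
\end{proof}

\end{document}
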